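\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\bL}{\underline{L}}
\newcommand{\ba}{\underline{\alpha}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\ein}{e_{\mathrm{in}}}
\newcommand{\snabla}{{\slash\!\!\!\!\nabla}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Soliton resolution on black hole backgrounds]
{Soliton Resolution for Semi-Linear Waves on Schwarzschild and Kerr Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the final state of large solutions to cubic wave equations outside a black hole. The potential energy is a positive definite quartic form plus an arbitrary short range polynomial of degree at most four, so there may be many stationary solutions, stable or not. On every subextremal Kerr background we show that a solution with localized data and bounded total energy splits, in the energy norm, into outgoing radiation and a part which approaches the set of stationary solutions. No smallness, spectral condition or symmetry of the solution is assumed. For coercive potentials the energy bound holds for all data on Schwarzschild space, and for all axisymmetric data on Kerr.
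\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the late time behavior of large non-linear waves outside a black hole. The background is the manifold with boundary
\[
 \mathcal M=\RR\times[r_+,\infty)\times\Sp ,\qquad r_\pm=M\pm\sqrt{M^2-a^2},\qquad |a|<M ,
\]
with the Kerr metric. In Boyer--Lindquist coordinates this is
\[
 g=-\frac{\Delta}{\Sigma}(dt-a\sin^2\theta\,d\varphi)^2+\frac{\Sigma}{\Delta}dr^2+\Sigma\,d\theta^2
 +\frac{\sin^2\theta}{\Sigma}\big(a\,dt-(r^2+a^2)d\varphi\big)^2 ,
\]
where $\Delta=(r-r_+)(r-r_-)$ and $\Sigma=r^2+a^2\cos^2\theta$. The boundary $\HH=\{r=r_+\}$ is the future event horizon, and $a=0$ is Schwarzschild space. We study fields $\phi$ with values in $\RR^d$ which solve
\begin{equation}\label{nlw}
 \Box_g\phi=f(x,\phi),\qquad f=\nabla_zF,\qquad F(x,z)=F_0(z)+\sum_{1\le|\mu|\le4}c_\mu(x)z^\mu .
\end{equation}
Here $F_0$ is a positive definite homogeneous quartic polynomial. The $c_\mu$ are time independent $C^1$ functions with $|c_\mu|\le Cr^{-4}$, axisymmetric if $a\neq0$. They may have any size and any sign. The basic example is $\Box_g\phi=|\phi|^2\phi+V(x)\phi$. Our question is this: what is left of a solution of arbitrary size once it has finished radiating?

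For small solutions of pure power equations, nothing is left. Blue and Sterbenz \cite{BSt} proved a conformal energy estimate on Schwarzschild space and deduced small data scattering for powers above the cubic one. Linear decay is now known for all $|a|<M$ \cite{DRS1}, and small data global existence on slowly rotating backgrounds holds for all powers above $1+\sqrt2$ \cite{LMSTW}. The recent works \cite{Hi,Sz} on the stability of Kerr also concern small perturbations. For large data, the closest results are those of Blue--Soffer \cite{BSo1} and Mei--Wei--Yang \cite{MWY}. They treat defocusing powers on Schwarzschild space, where a single Morawetz multiplier has a good sign on both the linear and the non-linear terms and forces the solution to decay.

That approach cannot work for \eqref{nlw}, because the black hole can support non-zero stationary solutions. The expected answer is then \emph{soliton resolution}: the solution should split into a stationary state and radiation. In flat space, results of this kind include \cite{DKM,JLX} for radial solutions, and the one dimensional and point interaction models surveyed in \cite{KK}. The lack of a monotonicity formula for non-radial problems with a potential is discussed in \cite{JLSX}. On Schwarzschild space, relaxation to static states was studied numerically in \cite{BRZ} for spherically symmetric Yang--Mills fields. We prove soliton resolution for \eqref{nlw} without symmetry, in the full range $|a|<M$.

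To state the result we use the Kerr-star coordinates $(t,r,\omega)$ of \cite{DRS1}. They arise by adding functions of $r$ to $t$ and $\varphi$. They are regular on $\HH$, agree with Boyer--Lindquist coordinates for large $r$, and have spacelike slices. We put $x=r\omega$, $dx=r^2dr\,d\omega$, $\partial=(\partial_t,\nabla_x)$, and
\begin{gather*}
 T=\partial_t,\qquad Z=\partial_\varphi,\qquad K=T+\Omega Z,\qquad \Omega=\frac{a}{r_+^2+a^2},\\
 \DD\phi=(\partial\phi,\phi/r),\qquad e[\phi]=|\DD\phi|^2+|\phi|^4 .
\end{gather*}
The Killing field $K$ generates $\HH$. The retarded time is $u=t-r^*$, where $r^*$ is smooth on $[r_+,\infty)$, has positive derivative, and equals $r+2M\ln(r-2M)$ for large $r$. Let $\St$ be the set of solutions $Q$ of \eqref{nlw} with $\int e[Q]\,dx<\infty$ and $TQ=KQ=0$. These are stationary, and also axisymmetric when $a\ne0$. We measure distances in $\St$ by the norm $\|\nabla_xQ\|_{L^2}+\|Q\|_{L^4}$.

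\begin{thm}[Soliton resolution]\label{main}
Let $|a|<M$, and let $\phi$ solve \eqref{nlw} for $t\ge0$, with $\int_{t=0}r\,e[\phi]\,dx<\infty$. Suppose that its total energy, including the flux into the black hole, is bounded:
\begin{equation}\label{bdd}
 \sup_{t\ge0}\int e[\phi](t)\,dx+\int_{\HH\cap\{t\ge0\}}|K\phi|^2\,dt\,d\omega<\infty .
\end{equation}
Then there are a radiation field $G\in L^2(\RR\times\Sp)$, a compact connected set $\St_\phi\subset\St$, and elements $Q_t\in\St_\phi$ such that
\begin{equation}\label{res}
 \big\|\partial\phi(t)-(0,\nabla_xQ_t)-r^{-1}G(u,\omega)\,\partial u\big\|_{L^2(dx)}
 +\|\phi(t)-Q_t\|_{L^4(dx)}\longrightarrow0
\end{equation}
as $t\to\infty$. In particular, if $\St$ is totally disconnected (for instance countable), then $Q_t$ is a single stationary solution.
\end{thm}

\begin{thm}[The unconditional cases]\label{uncond}
Suppose that $F(x,z)\ge c|z|^4-Cr^{-4}$ for some $c>0$. This is automatic if $F-F_0$ has degree at most three. If $a=0$, or if $|a|<M$ and the data are axisymmetric, then every finite energy solution of \eqref{nlw} exists for all $t\geq 0$ and satisfies \eqref{bdd}. Thus on Schwarzschild space \eqref{res} holds for all data with $\int r\,e[\phi]\,dx<\infty$.
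\end{thm}

\begin{rem}
Two examples show the range of these statements. If $z\cdot f(x,z)\ge0$, then $\St=\{0\}$; see Section \ref{sec_schw}. So on every subextremal Kerr background, a solution of $\Box_g\phi=|\phi|^2\phi$ with localized data either violates \eqref{bdd} or scatters, and it scatters if it is axisymmetric.

Next take $a=0$ and $\Box_g\phi=\phi^3-Ar^{-6}\phi$. The last term is the coupling to the Gauss--Bonnet invariant used in models of spontaneous scalarization \cite{DY,Si}. For large $A$ the zero solution is unstable. Minimizing the static energy, over all functions or over those odd under a reflection, gives non-zero elements of $\St$, and the latter are not spherically symmetric. Theorems \ref{main} and \ref{uncond} say that every localized disturbance relaxes to the static states. No periodic or chaotic motion can persist.
\end{rem}

\begin{rem}
The theorems have the following limits. For $a\ne0$ and data without symmetry, \eqref{bdd} is a hypothesis. Superradiance destroys the coercivity of the conserved energy, and even a non-negative linear potential can create growing modes \cite{Mo}. We obtain no rate in \eqref{res}. We also do not exclude that $Q_t$ drifts when $\St$ contains a continuum. Such drift does occur for the focusing energy critical equation in flat space \cite{CHS}.
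\end{rem}

\begin{rem}
The idea of the proof is to use the horizon as an observer. The flux through $\HH$ is finite, so every late time limit of $\phi$ satisfies $K\phi=0$ on $\HH$. We show that these limits are localized in space and analytic in time. The reason for analyticity is that a wave of frequency $\lambda$ leaves the trapped region within time $O(\lambda^{1/2})$, while the non-linearity feeds that frequency only at the rate $\lambda^{-2/3}$. Unique continuation then gives $K\phi=0$ everywhere. Finally, a rigidly rotating field of finite energy has to be stationary.

Several ingredients come from earlier work. The combination of analytic regularization and unique continuation was developed for damped waves by Hale--Raugel \cite{HR} and Joly--Laurent \cite{JL1,JL2}; the last paper allows some trapping. See also \cite{LL}. Unique continuation under partial analyticity goes back to \cite{Ta1,RZ}. Continuation from the Kerr horizon, and the pseudo-convexity of $r$ modulo $T$, are due to Ionescu--Klainerman \cite{IK}. Our multiplier at the trapped set is of the frequency dependent type used by Blue--Soffer \cite{BSo2}, and the structure of trapping on Kerr is known from \cite{DRS1}. The far field estimates are time dependent variants of the $r^p$ method \cite{DR2}, and the last step follows Kato \cite{Ka}. We prove all of these in the form needed here, which is global in time and at the regularity of the energy.
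\end{rem}

\section{Preliminary Setup}

We rescale so that $r_+=1$, and fix a large constant $R_0$. Implicit constants may depend on $M$, $a$, $F$ and, in non-linear arguments, on the solution. Mixed norms $L^pL^q$ refer to $dt$ and $dx$. Local function spaces include the horizon unless we say otherwise. We write $\snabla=r^{-1}\nabla_\omega$.

Solutions of $\Box_g\psi=N$, with $\DD\psi\in L^2$ initially and $N\in L^1_{loc}L^2$, are understood through Duhamel's formula. This class is closed under weak limits. Its elements are limits of smooth solutions with bounded support on each slice, and this justifies our integrations by parts. Since $\|\psi\|_{L^6}\lesssim\|\DD\psi\|_{L^2}$ and $|f|\lesssim|z|^3+r^{-4}$, Picard iteration solves \eqref{nlw} for as long as $\|\DD\phi\|_{L^2}$ stays bounded. The condition $\phi\in L^4$ persists, because $\phi(t)-\phi(0)\in H^1$.

We quote four facts about the linear equation.

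\smallskip\noindent\emph{Boundedness and decay} \cite[Theorem 3.1, Corollary 3.1]{DRS1}. There is a compact interval $J_0\subset(r_+,\infty)$ such that solutions of $\Box_g\psi=0$ satisfy
\begin{equation}\label{drs}
 \sup_{t\ge0}\|\DD\psi(t)\|_{L^2}^2+\int_0^\infty\!\!\int\big(1_{r\notin J_0}\,r^{-2}|\DD\psi|^2+r^{-4}|\psi|^2\big)dx\,dt\lesssim\|\DD\psi(0)\|_{L^2}^2 .
\end{equation}
Also $\DD\psi(t)\to0$ in $L^2_{loc}$ for smooth data of bounded support, and hence by density for all finite energy data.

\smallskip\noindent\emph{Radiation fields} \cite{Fr,DRS2}. If $\Box_g\psi=0$ and the data are smooth with bounded support, then $r\psi$ extends smoothly to future null infinity.

\smallskip\noindent\emph{The red-shift} \cite[Theorem 7.1]{DR1}. Near $\HH$ there is a $T$-invariant future timelike vector field $\mathbf N$ whose deformation tensor, contracted with the energy-momentum tensor of a free field $\psi$, is at least $c|\partial\psi|^2$.

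\smallskip\noindent\emph{Local Strichartz estimates} \cite{Ta2}. On a time interval of length one,
\begin{equation}\label{str}
 \|\psi\|_{L^3L^{18}}\lesssim\|\DD\psi\|_{L^\infty L^2}+\|\Box_g\psi\|_{L^1L^2}.
\end{equation}
Here one extends the data and source across $\HH$ and uses the domain of dependence. By cutting off and rescaling, \eqref{str} also holds uniformly on intervals of length $R\geq1$, with the left side taken over $R\le r\le2R$ and the right side over $R/2\le r\le4R$.

\smallskip
In Boyer--Lindquist coordinates,
\begin{equation}\label{P}
 P:=\Sigma\Box_g=\partial_r\Delta\partial_r-\Delta^{-1}W^2+\CC ,
\end{equation}
where $W=(r^2+a^2)T+aZ$ and $\CC=\Delta_\omega+2aTZ+a^2\sin^2\theta\,T^2$. The operator $\CC$ is symmetric and independent of $r$, and
\begin{equation}\label{C}
 -\la\CC\psi,\psi\ra=\|\partial_\theta\psi\|^2+\big\|(a\sin\theta\,T+\tfrac1{\sin\theta}Z)\psi\big\|^2\ge\tfrac12\|\nabla_\omega\psi\|^2-a^2\|T\psi\|^2 .
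\end{equation}
With $s=\int_{r_+}^r\Delta^{-1/2}dr$ and $y=\Delta^{1/4}\psi$, formula \eqref{P} becomes
\begin{equation}\label{Ps}
 \Delta^{1/4}P\psi=y_{ss}-\Delta^{-1}W^2y+\CC y-b_0(s)y ,
\end{equation}
where $b_0$ is bounded on each region $r\ge r_1>r_+$.

For $r\ge R_0$ we put $D=1-2M/r$, $L=\partial_t+D\partial_r$, $\bL=\partial_t-D\partial_r$, and
\[
 \alpha=\alpha[\psi]=r^{-1}L(r\psi),\qquad\ba=r^{-1}\bL(r\psi).
\]
All of our far field estimates come from one identity.

\begin{lem}\label{id_lem}
Let $\Box_g\psi=\kappa\nabla F_0(\psi)+N$ with $\kappa\in\{0,1\}$, and put $\beta^2=|\snabla\psi|^2+2\kappa F_0(\psi)$. Let $w(t,r)\ge0$ be bounded and Lipschitz, and zero for $r\le R_0$. Then
\begin{multline}\label{id}
 \Big[\int w\,(D^{-1}|\alpha|^2+\beta^2)\,dx\Big]_{t_1}^{t_2}\\
 =\iint\Big(D^{-1}(\bL w)|\alpha|^2+\big(r^2L(r^{-2}w)+2Mr^{-2}w\big)\beta^2\Big)dx\,dt+\mathrm{Err},
\end{multline}
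where
\begin{multline*}
 |\mathrm{Err}|\lesssim\sum_{i=1,2}\int_{t=t_i}r^{-2}w|\DD\psi|^2
 +\iint\big(w|N|+r^{-2}(w+|\partial w|)|\DD\psi|\big)|\alpha|\\
 +\iint(r^{-3}w+r^{-2}|Lw|)|\DD\psi|^2 .
\end{multline*}
The same holds with $L$ and $\bL$ interchanged, $\ba$ in place of $\alpha$, and the sign of $2Mr^{-2}w$ reversed.
\end{lem}

\begin{proof}
Let $\Box_0$ be the Schwarzschild wave operator of mass $M$, and let $\Psi=r\psi$. Then
\[
 L\bL\Psi-Dr^{-2}\big(\Delta_\omega\Psi-\kappa\nabla F_0(\Psi)\big)=-DrN',\qquad
 N'=N+2Mr^{-3}\psi-(\Box_g-\Box_0)\psi .
\]
Multiply by $2wL\Psi$ and integrate with respect to $dt\,dr^*d\omega$. This gives \eqref{id} with $\mathrm{Err}=-2\iint wN'\cdot\alpha\,dx\,dt$. In the coordinates $(t,x)$ we have $\Box_g-\Box_0=\partial_\mu h^{\mu\nu}\partial_\nu+O(r^{-3})\partial$, with $h=O(r^{-2})$ and $\partial h=O(r^{-3})$. Integrate $\partial_\mu$ by parts, and use
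\[
 h^{\mu\nu}\partial_\nu\psi\cdot\partial_\mu\alpha=\tfrac12L(h^{\mu\nu}\partial_\mu\psi\cdot\partial_\nu\psi)+O(r^{-3}|\DD\psi|^2).
\]
An integration by parts in $L$ gives the stated bound.
\end{proof}

We write $\ein=|\alpha|^2+\beta^2$. This is the part of the energy density which is not outgoing.

For $R=1,2,4,\dots$ and $t_0\in\RR$, let $\mathcal B=[t_0,t_0+R]\times\{R\le r\le2R\}$. For functions on all of $\mathcal M$ we define
\[
 \|\psi\|_X=\sup_{R,t_0}R^{\frac14}\big(\|\DD\psi\|_{L^\infty L^2(\mathcal B)}+\|\psi\|_{L^3L^{18}(\mathcal B)}\big),\qquad
 \|N\|_Y=\sup_{R,t_0}R^{\frac14}\|N\|_{L^1L^2(\mathcal B)} .
\]
The energy of a function in $X$ stays localized for all time. The main step towards Theorem \ref{main} is the following statement.

\begin{thm}[Rigidity]\label{rigid}
Let $\phi\in X$ solve \eqref{nlw} on all of $\mathcal M$, and suppose that its trace on $\HH$ is invariant under the flow of $K$. Then $T\phi=K\phi=0$.
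\end{thm}

We prove this in Section \ref{sec_rigid}, and deduce Theorem \ref{main} in Section \ref{sec_scat}.

\subsection{Schwarzschild space and axial symmetry}\label{sec_schw}
We first show that \eqref{bdd} holds when there is no superradiance.

\begin{proof}[Proof of Theorem \ref{uncond}]
Let $\mathbb T^0$ be the free energy-momentum tensor of $\phi$, and let $\mathbb T=\mathbb T^0-Fg$. Then $\nabla^\mu\mathbb T_{\mu\nu}=-(\partial_\nu F)(x,\phi)$, so the current of $T$ is conserved. Axial symmetry is preserved by the evolution. In both cases of the theorem we therefore have $T\phi=K\phi$, and the flux through $\HH$ is $|K\phi|^2$. Since $Z$ is tangent to the slices, whose unit normal we call $\mathbf n$, we also have $\mathbb T^0(T,\mathbf n)=(r^2+a^2)^{-1}\mathbb T^0(W,\mathbf n)$. The field $W$ is timelike for $r>r_+$. By the lower bound on $F$, conservation of energy gives, for each $r_1>r_+$,
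\[
 \sup_t\Big(\int_{r\ge r_1}|\partial\phi|^2dx+\int|\phi|^4dx\Big)+\int_\HH|K\phi|^2\le C(r_1).
\]

Choose $r_1$ so that the red-shift inequality holds for $r\le r_1$. Let $E(t)$ be the $\mathbb T$-energy of $\chi(r)\mathbf N$, where $\chi\ge0$ is supported near $\HH$ and equals one for $r\le r_1$. The terms containing $F$, and those supported in $r\ge r_1$, are $O(1)$ on each slice by the last display. The horizon flux density is bounded below, because $F$ is. Hence $E'\le-cE+C$, and $E$ is bounded. Hardy's inequality controls $\phi/r$. This proves global existence and \eqref{bdd}.
\end{proof}

Note also that $Q\in\St$ solves $\partial_r\Delta\partial_rQ+\Delta_\omega Q=\Sigma f(x,Q)$. Pairing this with $Q$ produces no boundary term, since $\Delta(r_+)=0$. So $\St=\{0\}$ whenever $z\cdot f\ge0$.

\section{Proof of the Rigidity Theorem}\label{sec_rigid}

The proof has five steps:
\begin{enumerate}
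\item Control of the energy far from the black hole.
\item Escape from the trapped region.
\item Analyticity in time.
\item Unique continuation from the horizon.
\item Absence of rotating waves.
\end{enumerate}
The first two will be used again in Section \ref{sec_scat}. The \emph{spectrum} of a function means the support of its Fourier transform in $t$. We let $\Pi_{\le\lambda}$ be a Littlewood--Paley multiplier in $t$, with symbol equal to one on $[-\lambda,\lambda]$ and supported in $[-2\lambda,2\lambda]$. We put $\Pi_\lambda=\Pi_{\le\lambda}-\Pi_{\le\lambda/2}$.

\subsection*{Step 1: The far region}
Let $\Gamma(y)=3y^2-2y^3$ for $0\le y\le1$, and $\Gamma(y)=1$ for $y\ge1$. Thus $\Gamma(y)\approx\min(1,y^2)$.

\begin{lem}\label{far_lem}
Let $\psi$ be as in Lemma \ref{id_lem}, and let $E=\sup_{[t_1,t_2]}\int(|\DD\psi|^2+\kappa|\psi|^4)dx$. Let $\rho(t)\ge R\ge8R_0$ be Lipschitz, with $-\frac14\le\rho'\le1$. Then, with $\Gamma=\Gamma(r/\rho)$,
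\begin{multline}\label{far}
 \int_{t=t_2,\ r\ge\rho}\ein+\iint_{\rho/4\le r\le\rho/2}\frac{\ein}{\rho}
 \ \lesssim\ \int_{t=t_1}\Gamma\,(|\DD\psi|^2+\kappa|\psi|^4)\\
 +E\Big(R^{-2}+\int_{t_1}^{t_2}\frac{dt}{\rho^2}\Big)+\iint\Gamma\,|N||\DD\psi| .
\end{multline}
\end{lem}

\begin{proof}
Use \eqref{id} with $w=\chi_0(r)\Gamma$, where $\chi_0$ is zero for $r\le R_0$ and one for $r\ge2R_0$. We have $|\partial\Gamma|\lesssim\Gamma/r$ and $\Gamma/r^2\lesssim\rho^{-2}$. So the following are all $O(\rho^{-2}E)$ on each slice: the terms containing $\chi_0'$, the bulk errors not containing $N$, the term $2Mr^{-2}w\beta^2$, and the effect of replacing $D$ by $1$ in the bulk. What remains has a sign. For $y=r/\rho<1$,
\[
 (\partial_r-\partial_t)\Gamma=\frac{6y(1-y)(1+y\rho')}{\rho},\qquad
 -r^2(\partial_t+\partial_r)\frac{\Gamma}{r^2}=\frac{y^2\big(2+6\rho'(1-y)\big)}{\rho}.
\]
For $y>1$ these quantities are $0$ and $2/r$. Both are non-negative, and both are $\gtrsim1/\rho$ when $\frac14\le y\le\frac12$.
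\end{proof}

As a consequence, if $\psi\in X$ has spectrum outside $(-\frac12,\frac12)$, then
\begin{equation}\label{Xfar}
 \|\psi\|_X\lesssim\|\DD\psi\|_{L^\infty L^2}+\|\Box_g\psi\|_Y .
\end{equation}
To see this, take $\kappa=0$ and $\rho=R+(t_2-t)/4$, and let $t_1\to-\infty$. The term at $t_1$ tends to zero because $\psi\in X$. Splitting into boxes $\mathcal B$ of dyadic size $R'$, we bound the last term of \eqref{far} by
\[
 \|N\|_Y\|\psi\|_X\sum_{R'}R'^{-\frac12}\sum_{j\ge0}\min\Big(1,\frac{R'^2}{(R+jR')^2}\Big)\lesssim R^{-\frac12}\|N\|_Y\|\psi\|_X .
\]
The time reversed argument controls $\ba$. Hence, for $R\ge8R_0$,
\[
 R^{\frac12}\sup_t\int_{r\ge R}\big(|\alpha|^2+|\ba|^2+|\snabla\psi|^2\big)dx\lesssim\|\DD\psi\|_{L^\infty L^2}^2+\|N\|_Y\|\psi\|_X .
\]
By the spectral condition, $\|\psi\|_{L^\infty L^2}\lesssim\|T\psi\|_{L^\infty L^2}$ on each annulus. So the left side controls all of $\DD\psi$ in $r\ge R$. Now \eqref{str} and Young's inequality give \eqref{Xfar}.

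\subsection*{Step 2: Escape from the trapped region}
We first show that trapping costs at most a quarter of a time derivative. We write $\la T\ra=(1-T^2)^{1/2}$.

\begin{lem}\label{trap_lem}
Let $J\subset(r_+,\infty)$ be a compact interval. For $\psi\in C_c^\infty(\RR\times J\times\Sp)$,
\[
 \|\la T\ra^{-\frac14}\partial\psi\|_{L^2L^2}\lesssim\|\Box_g\psi\|_{L^2L^2}+\|\psi\|_{L^2L^2}.
\]
\end{lem}

\begin{proof}
Decompose into the Boyer--Lindquist modes $e^{-i\sigma t+im\varphi}$. By \eqref{Ps},
\[
 y_{ss}+(\mathcal V+\CC)y=H:=\Delta^{1/4}P\psi+b_0y,\qquad\mathcal V=k^2/\Delta,\qquad k=(r^2+a^2)\sigma-am .
\]
Let $\nu=(\sigma^2+a^2m^2)^{1/2}$, which we may assume positive. Every critical point of $\mathcal V$ in $r>r_+$ is a non-degenerate minimum. Indeed, $\mathcal V_r=k\Delta^{-2}(2k_r\Delta-k\Delta_r)$. Where $k=0$ we have $\sigma\ne0$ and $\mathcal V_{rr}=2k_r^2/\Delta>0$. At any other critical point $k=2r\sigma\Delta/(r-M)$, so $k\sigma>0$ and
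\[
 \mathcal V_{rr}=\frac{4k\sigma\big((r-M)^3+M(M^2-a^2)\big)}{\Delta^2(r-M)}>0 .
\]
Take a compact interval $J'\subset(r_+,\infty)$ with $J$ in its interior. The functions $\nu^{-2}\mathcal V$ form a compact family on $J'$. So there is $c>0$ such that $\mathcal V_{ss}\ge c\nu^2$ wherever $|\mathcal V_s|\le c\nu^2$. Let $s_0$ minimize $\mathcal V$ on $J'$, and put $\xi=s-s_0$. It follows that $\xi\mathcal V_s\gtrsim\nu^2\xi^2$ on $J'$.

For a real function $b(s)$, integration by parts in $L^2(ds\,d\omega)$ gives
\begin{equation}\label{comm}
 \int4b_s|y_s|^2+(2b\mathcal V_s-b_{sss})|y|^2=-2\,\mathrm{Re}\,\la H,2by_s+b_sy\ra .
\end{equation}
Take $b=\xi$, and use Poincar\'e's inequality and $\|y\|^2\le2\|\xi y\|\|y_s\|$. This gives
\begin{equation}\label{half}
 \|y_s\|+\nu\|\xi y\|+(1+\nu)^{\frac12}\|y\|\lesssim\|H\| .
\end{equation}
Next take $b=\arctan(\gamma\xi)$, with $\gamma=\epsilon\nu^{1/2}$ and $0<\epsilon\le1$. By \eqref{half}, the right side of \eqref{comm} is $O(\|H\|^2)$. We have $b_s\gtrsim\gamma$ for $|\xi|\le2\nu^{-1/2}$, and $b\mathcal V_s\gtrsim\gamma\nu$ for $|\xi|\ge\nu^{-1/2}$. Both quantities are non-negative throughout. Also
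\[
 \nu\|y\|^2\lesssim\int_{|\xi|\le2\nu^{-1/2}}|y_s|^2+\nu\int_{|\xi|\ge\nu^{-1/2}}|y|^2 ,
\]
while $|b_{sss}|\lesssim\epsilon^2\gamma\nu$. For a small fixed $\epsilon$ we conclude that $\nu^{3/4}\|y\|\lesssim\|H\|$.

If $|am|\ge C|\sigma|$ with $C$ large, then $\mathcal V$ decreases on $J'$. So $|\xi|\gtrsim1$ on $J$, and \eqref{half} gives $\nu\|y\|\lesssim\|H\|$. Otherwise $\nu\lesssim|\sigma|$. In both cases $\nu\|y\|\lesssim\la\sigma\ra^{1/4}\|H\|$. Finally, pairing the equation with $y$ and using \eqref{C} gives $\|\nabla_\omega y\|^2\lesssim\nu^2\|y\|^2+\|H\|\|y\|$. Plancherel's theorem finishes the proof.
\end{proof}

It follows that for every bounded time interval $I$ and every $R\ge R_0$,
\begin{equation}\label{window}
 \|\la T\ra^{-\frac14}(1_I\DD\psi)\|_{L^2L^2(r\le R)}\lesssim R\big(\|\DD\psi\|_{L^\infty L^2}+\|\Box_g\psi\|_{L^1L^2(t\in I,\ r\le R+C|I|)}\big).
\end{equation}
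Indeed, suppose first that $\Box_g\psi=0$. Apply Lemma \ref{trap_lem} to $\chi_I(t)\chi(r)\psi$. Here $\chi=1$ near $J_0$, and $\chi_I$ is supported in $I$ and equals one except within unit distance of the endpoints. The commutator and the rest of $1_I\DD\psi$ are controlled by \eqref{drs}. The general case follows from Duhamel's formula, Minkowski's inequality and the finite speed of propagation.

The next lemma says that the local energy is determined by the incoming waves and the recent source.

\begin{lem}\label{mem_lem}
Let $\psi$ be defined on $\mathcal M$, with $\DD\psi\in L^\infty L^2$ and spectrum in $[-2\lambda,2\lambda]$, $\lambda\ge1$. Let $R\ge R_0$ and $\ell=\lambda^{1/2}R^4$. Then for every $t_0$,
\begin{multline}\label{mem}
 \|\DD\psi(t_0)\|_{L^2(r\le R)}\lesssim\|\alpha[\psi]\|_{L^\infty L^2(r\ge R)}+R^{-1}\|\DD\psi\|_{L^\infty L^2}\\
 +\|\Box_g\psi\|_{L^1L^2(|t-t_0|\le3\ell,\ r\le C\ell)} .
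\end{multline}
\end{lem}

\begin{proof}
Take $t_0=0$, and call the last term $\mathcal N$. Write $\DD\psi=\Pi_{\le2\lambda}\DD\psi$ and apply \eqref{window} with $I=[-3\ell,3\ell]$. The kernel of $\Pi_{\le2\lambda}$ decays rapidly, which controls the contribution of the times outside $I$. We obtain
\begin{equation}\label{window2}
 \|\DD\psi\|_{L^2L^2(-2\ell\le t\le0,\ r\le R)}\lesssim\lambda^{\frac14}R\,\big(\|\DD\psi\|_{L^\infty L^2}+\mathcal N\big).
\end{equation}
Let $\vartheta=\vartheta_0((t-r)/\ell)$, where $\vartheta_0$ is zero on $(-\infty,-2]$ and one on $[-1,\infty)$. For $t\le0$ its support lies in $\{t\ge-2\ell,\ r\le2\ell\}$. For the flat wave operator,
\[
 [\Box,\vartheta]\psi=-2\ell^{-1}\vartheta_0'\,r^{-1}(\partial_t+\partial_r)(r\psi).
\]
The metric differs from the flat one by $O(r^{-1})$, with derivatives $O(r^{-2})$. Hence
\[
 |[\Box_g,\vartheta]\psi|\lesssim\ell^{-1}\big(1_{r\ge R}|\alpha|+(1_{r\le R}+R^{-1})|\DD\psi|\big).
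\]
By \eqref{drs} and Duhamel's formula, $\|\DD(\vartheta\psi)(0)\|_{L^2}$ is bounded by the $L^1L^2$ norm of $\Box_g(\vartheta\psi)$ over $[-2\ell,0]$. On $r\le R$ we use Cauchy--Schwarz and \eqref{window2}. Since $\ell^{-1/2}\lambda^{1/4}R=R^{-1}$, this gives \eqref{mem}.
\end{proof}

\subsection*{Step 3: Analyticity in time}
Let $\psi\in X$ and $\lambda\ge1$. Applying \eqref{mem} to $\Pi_\lambda\psi$, and using the definition of $X$ for $r\ge R$, we get
\[
 \|\DD\Pi_\lambda\psi\|_{L^\infty L^2}\lesssim R^{-\frac14}\|\Pi_\lambda\psi\|_X+\lambda^{\frac12}R^4\|\Pi_\lambda\Box_g\psi\|_Y .
\]
Insert this into \eqref{Xfar} and fix a large $R$. The result is $\|\Pi_\lambda\psi\|_X\lesssim\lambda^{1/2}\|\Pi_\lambda\Box_g\psi\|_Y$.

Put $\delta_hN=N(\cdot+h)-N$, the translation being in $t$, and $[N]=\sup_{h\ne0}|h|^{-2/3}\|\delta_hN\|_Y$. The kernel of $\Pi_\lambda$ has mean zero, so $\|\Pi_\lambda N\|_Y\lesssim\lambda^{-2/3}[N]$. Summing over dyadic $\lambda>\Lambda$ gives
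\begin{equation}\label{high}
 \|\psi\|_X\le\|\Pi_{\le\Lambda}\psi\|_X+C\Lambda^{-\frac16}[\Box_g\psi].
\end{equation}

On a dyadic annulus, or on the whole slice, interpolation between $L^2$ and $L^6$ shows that
\begin{equation}\label{diff}
 \|\delta_h\psi\|_{L^\infty L^{18/7}}\lesssim|h|^{\frac23}\|\DD\psi\|_{L^\infty L^2}.
\end{equation}
On a time interval of length $R$, H\"older's inequality gives
\begin{equation}\label{holder}
 \|\psi_1\psi_2\psi_3\|_{L^1L^2}\le R^{\frac13}\|\psi_1\|_{L^3L^{18}}\|\psi_2\|_{L^3L^{18}}\|\psi_3\|_{L^\infty L^{18/7}} .
\end{equation}
Since $\frac13-\frac34<-\frac14$, these two estimates imply
\begin{equation}\label{tri}
 [\psi_1\psi_2\psi_3]\lesssim\|\psi_1\|_X\|\psi_2\|_X\|\psi_3\|_X .
\end{equation}

Now let $\phi$ be as in Theorem \ref{rigid}. The function $1/r$ belongs to $X$. Moreover $f(x,\phi)$ is a finite sum of terms $c(x)\psi_1\psi_2\psi_3$, where $c$ is bounded and each $\psi_i$ is either $1/r$ or a component of $\phi$.

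Suppose that $T^j\phi\in X$ for $j\le k$, and apply \eqref{high} and \eqref{tri} to $\psi=\delta_hT^k\phi$. The terms in which $\delta_hT^k$ falls on one factor are absorbed when $\Lambda$ is large. All other terms, including $\Pi_{\le\Lambda}\psi$, are $O(|h|)$. So $\|\delta_hT^k\phi\|_X=O(|h|)$, and $T^{k+1}\phi\in X$.

By induction the numbers $a_k=\|T^k\phi\|_X/k!$, $k\ge1$, are finite. Put $a_0=1+\|\phi\|_X$. By \eqref{high}, \eqref{tri} and Bernstein's inequality,
\[
 a_k\le C\frac{(C\Lambda)^k}{k!}+C\Lambda^{-\frac16}\sum_{i+j+l=k}a_ia_ja_l ,\qquad k\geq 1.
\]
So the polynomials $A_n(\eta)=\sum_{k=1}^na_k\eta^k$ satisfy, for $\eta\geq0$,
\[
 A_n\le C(e^{C\Lambda\eta}-1)+C\Lambda^{-\frac16}\big((a_0+A_n)^3-a_0^3\big).
\]
Choose $\Lambda$ so that the last term is at most $A_n/2$ whenever $A_n\le1$. Then choose $\eta_0>0$ so that the first term is at most $\frac14$ for $\eta\le\eta_0$. Continuity in $\eta$ gives $A_n(\eta_0)\le\frac12$ for all $n$. Together with the Sobolev inequality in $t$, this proves
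\begin{equation}\label{anal}
 \|T^k\phi\|_X+\|T^k\phi\|_{L^\infty L^{18}}\le C^{k+1}k!,\qquad k\ge0 .
\end{equation}

\subsection*{Step 4: Unique continuation from the horizon}
We use a Carleman estimate whose weight is only H\"older continuous at $\HH$. Let $\Phi(r)=\int_{r_+}^r\Delta^{-3/4}dr$. In this step $\|\cdot\|$ is the norm of $L^2(\mathcal M,dt\,dr\,d\omega)$, and
\[
 \|\psi\|_\tau=\tau^{\frac32}\|e^{-\tau\Phi}\psi\|+\|e^{-\tau\Phi}\partial\psi\|+\|\partial(e^{-\tau\Phi}\psi)\| .
\]

\begin{lem}\label{carl_lem}
Fix $r_2>r_+$. Let $\psi\in H^1(\mathcal M)$ vanish on $\HH$ and for $r\ge r_2$, with $\Box_g\psi\in L^2$. Then for all $\tau\geq\tau_0(r_2)$,
\begin{equation}\label{carl}
 \|\psi\|_\tau\le C(r_2)\big(\|e^{-\tau\Phi}\Box_g\psi\|+\tau^{\frac12}\|e^{-\tau\Phi}T\psi\|\big).
\end{equation}
\end{lem}

\begin{proof}
We first reduce to $\psi\in C_c^\infty(r>r_+)$. Mollify along the Killing fields $T$ and $Z$. Then $\psi$ and $W\psi$ are in $H^1$ and vanish on $\HH$, so $\psi/\Delta$ and $W\psi/\Delta$ are in $L^2$ by Hardy's inequality. Cut off the region $r-r_+\lesssim\epsilon$. The commutator with $P$ is supported in that region and is $O(|\partial\psi|+\Delta^{-1}|W\psi|+\Delta^{-1}|\psi|)$, so it tends to zero in $L^2$. A cutoff in $t$ and Friedrichs' lemma complete the reduction.

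Work in Boyer--Lindquist coordinates, with a prime for $\partial_r$. Let $v=e^{-\tau\Phi}\psi$ and $q=\tau\Delta^{1/4}$. Then $e^{-\tau\Phi}P\psi=Sv+(2qv'+q'v)$, where $S=P+\tau^2\Delta^{-1/2}$. For a real function $b(r)$, integration by parts using \eqref{P} gives
\begin{multline}\label{cid}
 2\la Sv,2bv'+b'v\ra=\int(2b\Delta'-4b'\Delta)|v'|^2+\big(\tau^2b\Delta'\Delta^{-\frac32}+(\Delta b'')'\big)|v|^2\\
 +\int2b\Delta'\Delta^{-2}|Wv|^2-8br\Delta^{-1}Wv\cdot Tv .
\end{multline}
We have $\Delta'\ge r_+-r_->0$. For $b\ge0$ the last integrand is at least
\[
 b\Delta'\Delta^{-2}|Wv|^2-16br^2|Tv|^2/\Delta' .
\]

Take $b=q$. The coefficient of $|v'|^2$ is $q\Delta'\ge0$. Also
\[
 (\Delta q'')'=\tfrac9{64}\tau\Delta^{-\frac74}\Delta'^3+O(\tau\Delta^{-\frac34}),
\]
and the error here is absorbed by $\tau^3\Delta'\Delta^{-5/4}$. Expanding $\|e^{-\tau\Phi}P\psi\|^2$, we obtain
\[
 \|Sv\|+\tau^{\frac32}\|v\|\lesssim\|e^{-\tau\Phi}P\psi\|+\tau^{\frac12}\|Tv\| .
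\]
Next take $b=1$ in \eqref{cid}. This gives
\[
 \|v'\|+\|\Delta^{-1}Wv\|+\tau\|\Delta^{-\frac34}v\|\lesssim\|Sv\|+\|Tv\| .
\]
Finally, the formula for $\la Sv,v\ra$ and \eqref{C} give
\[
 \|\nabla_\omega v\|^2\lesssim\|Sv\|\|v\|+\|\Delta^{-\frac12}Wv\|^2+\tau^2\|\Delta^{-\frac14}v\|^2+\|Tv\|^2 .
\]
The radial derivative in Kerr-star coordinates is $v'-\Delta^{-1}Wv$ plus a bounded combination of $Tv$ and $Zv$. Also $|e^{-\tau\Phi}\partial\psi-\partial v|\le\tau\Delta^{-3/4}|v|$. So the last three displays prove \eqref{carl}.
\end{proof}

Let $\Theta$ be any element of the flow of $K$, and let $\zeta=\phi\circ\Theta-\phi$. The equation is invariant under $\Theta$. So $\Box_g\zeta=V\zeta$, where the matrix $V$ is a polynomial of degree two in $\phi$ and $\phi\circ\Theta$ with bounded time independent coefficients. All $T^k\zeta$ vanish on $\HH$. Fix $r_2>r_++1$. By \eqref{anal},
\[
 \|T^jV\|_{L^\infty L^9(r\le r_2)}\le C^{j+1}j! .
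\]

Let $\chi(r)$ be one for $r\le r_2-1$ and zero for $r\ge r_2$. Put
\[
 \psi_k=e^{-\gamma\la t\ra}\chi\,T^k\zeta,\qquad m_k=\|\psi_k\|_\tau ,
\]
and apply \eqref{carl} to $\psi_k$. The commutator with $e^{-\gamma\la t\ra}$ is $O(\gamma(|\partial\psi_k|+|\psi_k|))$. We absorb it by fixing a small $\gamma>0$, independent of $k$ and $\tau$. For the potential terms we use Leibniz's rule, $\frac19+\frac7{18}=\frac12$, and
\[
 \|e^{-\tau\Phi}\psi_k\|_{L^2L^{18/7}}\lesssim\|e^{-\tau\Phi}\psi_k\|^{\frac23}\,\|e^{-\tau\Phi}\psi_k\|_{H^1}^{\frac13}\lesssim\tau^{-1}m_k .
\]
The last term of \eqref{carl} is $O(\tau^{-1}(m_{k+1}+m_k))$. Therefore
\begin{equation}\label{rec}
 m_k\le\frac{C_1}\tau m_{k+1}+\frac{C_1}\tau\sum_{j=0}^k(C_1k)^jm_{k-j}+C_1^{k+1}k!\,e^{-\tau\Phi(r_2-1)} .
\end{equation}
Suppose that $\zeta$ is supported in $r\ge r_1$, where $r_1=r_+$ is allowed. By \eqref{anal} and Hardy's inequality we also have
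\begin{equation}\label{crude}
 m_k\le C_1^{k+1}k!\,\tau^{\frac32}e^{-\tau\Phi(r_1)} .
\end{equation}
The constant $C_1$ is independent of $k$, $\tau$ and $r_1$.

Let $\eta=2C_1/\tau$, $\delta=1/(12C_1^2)$ and $n=\lceil\delta\tau\rceil$. For large $\tau$ we have $C_1n\eta\le e^{-1}$. Multiply \eqref{rec} by $\eta^k$ and sum over $k<n$. For $\mathfrak m=\sum_{k<n}\eta^km_k$ this gives
\[
 \mathfrak m\le\tfrac12(\mathfrak m+\eta^nm_n)+2C_1\tau^{-1}\mathfrak m+2C_1e^{-\tau\Phi(r_2-1)} .
\]
Using \eqref{crude} for $m_n$, we conclude that
\[
 m_0\le\mathfrak m\lesssim\tau^{\frac32}e^{-\tau(\Phi(r_1)+\delta)}+e^{-\tau\Phi(r_2-1)} .
\]
Let $\tau\to\infty$. Then $\zeta=0$ where $\Phi<\min(\Phi(r_1)+\delta,\Phi(r_2-1))$. Starting from $r_1=r_+$, finitely many repetitions give $\zeta=0$ for $r<r_2-1$. Since $r_2$ and $\Theta$ were arbitrary, $K\phi=0$ on $\mathcal M$. This proves Theorem \ref{rigid} when $a=0$.

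\subsection*{Step 5: Absence of rotating waves}
Let $a\ne0$. We now know that $T^k\phi=(-\Omega Z)^k\phi$, and that the spatial norms of these functions on annuli do not depend on $t$. The box $\mathcal B$ has length $R$ in time, so \eqref{anal} gives
\[
 \|T^k\phi(t)\|_{L^{18}(R\le r\le2R)}\lesssim_kR^{-\frac14-\frac13} .
\]
On $K$-invariant functions $W=(r^2-r_+^2)T$, so \eqref{P} gives
\[
 r^{-2}(\partial_r\Delta\partial_r+\Delta_\omega)\phi=O(|T^2\phi|+|f|).
\]
Fix $r_1>r_+$. Interior elliptic estimates on balls of fixed size give $|\phi|\lesssim r^{-7/12}$ for $r\ge r_1$. In the same way $T\phi\in H^2_{loc}(r>r_+)$.

Regard $y=\Delta^{1/4}T\phi$, on a Boyer--Lindquist slice, as a function of $s$ with values in $L^2(\Sp)$. A prime now denotes $\partial_s$, and $e^s\approx r$. By \eqref{Ps}, for $r\ge r_1$,
\[
 y''+\mathcal Ay=By,\qquad\mathcal A=-\Omega^2(r+r_+)^2\,\frac{r-r_+}{r-r_-}\,Z^2+\CC,\qquad|B|\lesssim r^{\frac56}.
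\]
Here $\CC\le0$ is evaluated at $T=-\Omega Z$, and $B=\Sigma\nabla_zf+b_0$. The function $y$ has mean zero in $\varphi$. Hence $\la\mathcal A'y,y\ra\gtrsim r^2\|Zy\|^2\ge r^2\|y\|^2$.

For $\tau>0$ and $\epsilon\ge0$, put $y_\tau=e^{\tau s}y$ and
\begin{align*}
 \mathcal G_{\tau,\epsilon}&=\|y_\tau'\|^2+\la(\tau^2+\mathcal A-\epsilon s)y_\tau,y_\tau\ra\\
 &=e^{2\tau s}\Big(\|y'\|^2+\la\mathcal Ay,y\ra+\tau(\|y\|^2)'+(2\tau^2-\epsilon s)\|y\|^2\Big).
\end{align*}
For $\epsilon$ below a fixed small constant, the equation gives
\begin{align*}
 \mathcal G_{\tau,\epsilon}'&=4\tau\|y_\tau'\|^2+2\la(B-\epsilon s)y_\tau,y_\tau'\ra+\la(\mathcal A'-\epsilon)y_\tau,y_\tau\ra\\
 &\ge4\tau\|y_\tau'\|^2-Cr^{\frac56}\|y_\tau\|\|y_\tau'\|+cr^2\|y_\tau\|^2 .
\end{align*}
This is non-negative on all of $r\ge r_1$ if $\tau$ is large. For $\tau=\frac18$ it is non-negative when $r$ is large. On the other hand, $T\phi\in X$ implies
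\begin{equation}\label{ydecay}
 \int_s^{s+1}\big(\|y'\|^2+\|y\|^2+r^2\|Zy\|^2\big)\lesssim e^{-s/2}.
\end{equation}

Suppose that $y$ is non-zero at some point of $r>r_1$. Fix a small $\epsilon>0$. For a large $\tau$, the function $\mathcal G_{\tau,\epsilon}$ is positive at that point, and hence at all larger $s$. By \eqref{ydecay} there are arbitrarily large $s$ at which $(\|y\|^2)'\le0$. At such a point, once $\epsilon s\ge2\tau^2$,
\[
 e^{-s/4}\mathcal G_{1/8,0}\ge e^{-2\tau s}\mathcal G_{\tau,\epsilon}>0 .
\]
So $\mathcal G_{1/8,0}$ is eventually bounded below by a positive constant. But \eqref{ydecay} and $\CC\le0$ give $\int_s^{s+1}\mathcal G_{1/8,0}\le Ce^{-s/4}$, a contradiction. Hence $T\phi=0$ for $r>r_1$. Since $r_1$ was arbitrary, Theorem \ref{rigid} is proved.\qed

\section{Scattering for Fields of Large Amplitude}\label{sec_scat}

From now on $\phi$ is as in Theorem \ref{main}, and $\ein$ is formed with $\kappa=1$. Three lemmas are needed. The first shows that no energy stays between the black hole and the radiation zone. The second describes the radiation zone, and the third describes bounded regions. We state them in this order. Put $\varrho=(1+\max(u,0))^{5/4}$.

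\begin{lem}[The intermediate region]\label{mid_lem}
For $R\ge8R_0$ and $U\in\RR$,
\begin{gather}
 \sup_{t\ge0}\int_{r\ge R}\ein\,dx\lesssim R^{-1},\label{in1}\\
 \int_0^\infty\!\!\int_{r\ge2R_0}\frac{r^2}{(r+\varrho)^2}\,\ein\,dx\,dt<\infty,\label{in2}\\
 \limsup_{t\to\infty}\int_{r\ge R,\ u\ge U}e[\phi]\,dx\lesssim R^{-1}\ln^2R+\varepsilon(U),\label{tight}
\end{gather}
where $\varepsilon(U)\to0$ as $U\to\infty$.
\end{lem}

\begin{lem}[The radiation field]\label{rad_lem}
There is $G\in L^2(\RR\times\Sp)$ such that for every $U$,
\begin{equation}\label{rad}
 \|\partial\phi(t)-r^{-1}G(u,\omega)\,\partial u\|_{L^2(u\le U)}\to0\qquad\text{as }t\to\infty .
\end{equation}
\end{lem}

\begin{lem}[Convergence of the local energy]\label{loc_lem}
Every sequence $t_n\to\infty$ has a subsequence along which $\DD\phi(t_n)\to\DD Q$ in $L^2_{loc}$ for some $Q\in\St$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{mid_lem}]
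The function $N=f(x,\phi)-\nabla F_0(\phi)$ satisfies $|N|\lesssim r^{-4}(1+|\phi|^3)$, so $\|r^2N\|_{L^\infty L^2}\lesssim1$. Take $t_1=0$ in \eqref{far}. The last term is $O(\int\rho^{-2}dt)$. The term at $t=0$ is $O(1/R)$, because $\Gamma\lesssim r/R$. The choice $\rho=R+(t_2-t)/4$ proves \eqref{in1}. Next, fix $t_0\geq1$. Take $\rho=2R+(t_0-t)/4$ for $t\le t_0$, and $\rho=2R+t-t_0$ for $t\ge t_0$. This gives
\begin{equation}\label{in3}
 \int_{t_0}^\infty\!\!\int_{\rho/4\le r\le\rho/2}\rho^{-1}\ein\,dx\,dt\lesssim R^{-1}.
\end{equation}

To prove \eqref{in2} we use \eqref{id} with $w=r^2/(r+\varrho)$, multiplied by cutoffs. Since $L\varrho=0$ and $0\le\bL\varrho\lesssim\varrho$,
\[
 -\bL w\ge\frac{Dw}r,\qquad-r^2L(r^{-2}w)=\frac{Dr^2}{(r+\varrho)^2},\qquad|Lw|\lesssim\frac wr,\qquad|\partial w|\lesssim w .
\]
At each point, either $\varrho\gtrsim\la t\ra^{5/4}$, or else $r\gtrsim\la t\ra$ and $\varrho\lesssim r^{5/4}$. In both cases
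\[
 r^{-3}w\lesssim\la t\ra^{-\frac54},\qquad r^{-2}w\lesssim r^{-\frac34}\frac{r^2}{(r+\varrho)^2}+\la t\ra^{-\frac54}.
\]
The second bound handles the term $2Mr^{-2}w\beta^2$, since $R_0$ is large. The bulk errors are at most
\[
 \epsilon r^{-1}w|\alpha|^2+C_\epsilon r^{-3}w\big(|r^2N|^2+|\DD\phi|^2\big).
\]
The first part is absorbed and the second is integrable. The boundary errors are $O(1)$, and the initial term is finite because $w\le r$.

The cutoffs are $\chi_0(r)$ and $\chi((t+r^*)/j)$, where $\chi$ decreases from one to zero on $[1,2]$. Terms containing $\chi_0'$ are $O(\la t\ra^{-5/4})$ on each slice. The second cutoff has derivatives $O(1/r)$, so its errors are of the integrable type above. It is annihilated by $\bL$, and its $L$ derivative has the favorable sign. Letting $j\to\infty$ proves \eqref{in2}.

We turn to \eqref{tight}. Let $\hat e=D^{-1}(|\alpha|^2+|\ba|^2)+2\beta^2$. The sum of the two identities in Lemma \ref{id_lem} is
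\[
 \Big[\int w\hat e\,dx\Big]_{t_0}^{t_2}=\iint\Big(D^{-1}\big((\bL w)|\alpha|^2+(Lw)|\ba|^2\big)+2(\partial_tw)\beta^2\Big)+\mathrm{Err}.
\]
Take $w=\chi_1(r/\rho)\chi_2(u/t_0)$ with $\rho=2R+t-t_0$. Here $\chi_1$ increases from zero to one on $[\frac14,\frac12]$, and $\chi_2$ decreases from one to zero on $[2,3]$. Then $Lw\ge0$, so the integrand is at least $-C|\partial w|\,\ein$. The terms with $\chi_1'$ contribute $O(1/R)$, by \eqref{in3}. On the support of $\chi_1\chi_2'$ we have $r\ge t_0/4$ and $\varrho\lesssim t_0^{5/4}$, so $r^2/(r+\varrho)^2\gtrsim t_0^{-1/2}$. By \eqref{in2}, the terms with $\chi_2'$ contribute $O(t_0^{-1/2})$. Since $r\ge\rho/4$ on the support of $w$, we also have $\mathrm{Err}=O(1/R)$.

Put $\mathcal R(U)=\liminf_{t\to\infty}\int_{u\le U}\hat e\,dx$. This is bounded and non-decreasing in $U$. Letting $t_2\to\infty$, we have shown that
\[
 \int_{r\ge R}\hat e(t_0)\,dx\le\mathcal R(\infty)+CR^{-1}+Ct_0^{-\frac12}.
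\]
With $\varepsilon(U)=\mathcal R(\infty)-\mathcal R(U)$, it follows that
\begin{equation}\label{tight2}
 \limsup_{t\to\infty}\int_{r\ge R,\ u\ge U}\hat e\,dx\le CR^{-1}+\varepsilon(U).
\end{equation}
It remains to estimate $\phi/r$, since $e[\phi]\lesssim\hat e+r^{-2}|\phi|^2$. Let $\Psi=r\phi$, so that $2D\Psi_r=r(\alpha-\ba)$. Applying \eqref{tight2} on each dyadic annulus below $R$, with $U\to\infty$, gives $\limsup_t\|\Psi(t,R)\|_{L^2(\Sp)}\lesssim\ln R$. Now \eqref{tight} follows from \eqref{tight2} and Hardy's inequality
\[
 \int_R^{R'}r^{-2}|\Psi|^2dr\le2R^{-1}|\Psi(R)|^2+4\int_R^{R'}|\Psi_r|^2dr .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{rad_lem}]
Let $\mathcal O=\{t\ge0,\ r\ge2R_0,\ u\le U\}$. By \eqref{in2}, $\ein$ is integrable over $\mathcal O$. Integrate the identity
\[
 L(r^{-1}|\Psi|^2)+Dr^{-2}|\Psi|^2=2r^{-1}\Psi\cdot L\Psi
\]
along the integral curves of $L$, and use Cauchy--Schwarz and the hypothesis on the data. This shows that $r^{-2}|\phi|^2$ is also integrable over $\mathcal O$.

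On the sphere $S_r$ of radius $r$, the Gagliardo--Nirenberg inequality and integration in $r$ give
\[
 \int_{S_r}|\phi|^6\lesssim\int_{S_r}|\phi|^4\cdot\int_{S_r}\big(|\snabla\phi|^2+r^{-2}|\phi|^2\big),\qquad
 \int_{S_r}|\phi|^4\le4\int_{|x|\ge r}|\phi|^3|\partial_r\phi|\,dx .
\]
Consequently, on every exterior region $r\ge R$,
\[
 \|\phi\|_{L^6}^3\lesssim\|\partial_r\phi\|_{L^2}\int\big(|\snabla\phi|^2+r^{-2}|\phi|^2\big)dx .
\]
Hence $1_{u\le U}f(x,\phi)\in L^1([0,\infty);L^2)$ for every $U$.

Property \eqref{rad} holds for solutions of $\Box_g\psi=0$ with smooth data of bounded support, because $r\psi$ is smooth at null infinity and vanishes for large negative $u$. By \eqref{drs} and density it holds for all finite energy data. By Duhamel's formula and dominated convergence it holds whenever $\Box_g\psi\in L^1([0,\infty);L^2)$.

For a large constant $C$, the function $u-C/r$ has timelike gradient when $r$ is large. So $u$ differs by a bounded amount from a time function of the form $t-\tilde r(r)$. By causality, $\phi$ agrees on $\{u\le U\}$ with the solution that has the same data and the source $1_{u\le U+C'}f(x,\phi)$. This proves \eqref{rad} for each $U$. The resulting profiles are consistent, and \eqref{bdd} shows that they define an element of $L^2(\RR\times\Sp)$.
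\end{proof}

\begin{proof}[Proof of Lemma \ref{loc_lem}]
By \eqref{bdd}, $f(x,\phi)\in L^\infty L^2$. By \eqref{str}, $\phi$ is uniformly bounded in $L^3L^{18}$ on unit time intervals. Let $\phi_n=\phi(\cdot+t_n)$. By the theorems of Rellich and Arzel\`a--Ascoli, a subsequence converges to some $\phi_\infty$ in $L^\infty L^{18/7}$ on compact sets. By \eqref{holder}, $f(x,\phi_n)\to f(x,\phi_\infty)$ in $L^1L^2$ on compact sets. Passing to the limit in Duhamel's formula, we see that $\phi_\infty$ solves \eqref{nlw} on $\mathcal M$, and that $\DD\phi_n(t)\rightharpoonup\DD\phi_\infty(t)$ for all $t$. From \eqref{tight},
\begin{equation}\label{tail}
 \sup_{t\in\RR}\int_{r\ge R}e[\phi_\infty]\,dx\lesssim R^{-1}\ln^2R .
\end{equation}
The Sobolev inequality then gives $\|f(x,\phi_\infty)\|_{L^1L^2(\mathcal B)}\lesssim R^{-1/2}\ln^3R$ for large $R$. So $\phi_\infty\in X$, by \eqref{str}. The traces of $\phi_n$ on $\HH$ converge weakly, and $K\phi_n\to0$ in $L^2_{loc}(\HH)$ by \eqref{bdd}. Theorem \ref{rigid} now shows that $\phi_\infty=Q\in\St$.

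It remains to make the convergence strong, that is, to exclude high frequency energy which lingers at the trapped set. Let $\phi_{lin}$ solve $\Box_g\phi_{lin}=0$ with the data of $\phi$. Its local energy tends to zero, and it satisfies \eqref{in1} with $\kappa=0$. Let $\zeta=\phi-\phi_{lin}$ for $t\ge0$, and $\zeta=0$ for $t<0$. Then
\[
 \DD\zeta\in L^\infty L^2,\qquad\|\alpha[\zeta]\|_{L^\infty L^2(r\ge R)}\lesssim R^{-\frac12},\qquad\Box_g\zeta=N:=1_{t\ge0}f(x,\phi).
\]
By \eqref{diff} and \eqref{holder}, $\|\delta_hN\|_{L^1L^2}\lesssim|h|^{2/3}$ uniformly on unit time intervals. The jump at $t=0$ contributes only $O(\min(|h|,1))$. So $\|\Pi_\lambda N\|_{L^1L^2}\lesssim\lambda^{-2/3}$ on these intervals. Apply \eqref{mem} to $\Pi_\lambda\zeta$ with $R=\lambda^{1/48}$, so that $\ell=\lambda^{7/12}$. For large $\lambda$ we obtain
\begin{equation}\label{smooth}
 \|\DD\Pi_\lambda\zeta\|_{L^\infty L^2(r\le\lambda^{1/48})}\lesssim\lambda^{-\frac1{96}} .
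\end{equation}

Now fix $\Lambda$, and apply \eqref{mem} to $\psi_n=\Pi_{\le\Lambda}\zeta(\cdot+t_n)-Q$. We have $\Box_g\psi_n\to0$ in $L^1L^2$ on compact sets. Hence
\[
 \limsup_{n\to\infty}\|\DD\psi_n(0)\|_{L^2(r\le R)}\lesssim R^{-\frac12}+\|\DD Q\|_{L^2(r\ge R)} .
\]
The left side is non-decreasing in $R$ and the right side tends to zero, so the left side vanishes. By \eqref{smooth}, the dyadic frequencies above $\Lambda$ contribute $O(\Lambda^{-1/96})$ on any fixed bounded region, uniformly in time. Letting $\Lambda\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\St_\phi$ be the set of all limits given by Lemma \ref{loc_lem}. It is the limit set of a continuous precompact curve in $H^1_{loc}$, so it is compact and connected in that topology. By the uniform bound \eqref{tail}, the same is true in the norm of $\St$. Take $G$ from Lemma \ref{rad_lem}, and choose $Q_t\in\St_\phi$ to minimize the left side of \eqref{res}.

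It suffices to prove \eqref{res} along any sequence $t_n\to\infty$ for which $\DD\phi(t_n)\to\DD Q$ in $L^2_{loc}$, with $Q$ in place of $Q_{t_n}$. The $L^4$ term tends to zero by local convergence and \eqref{in1}. For the $L^2$ term we split the slice into
\[
 \mathcal R_1=\{r\le R\},\qquad\mathcal R_2=\{r\ge R,\ u\ge U\},\qquad\mathcal R_3=\{u\le U\}.
\]
On $\mathcal R_1$ the radiation term tends to zero, and Lemma \ref{loc_lem} applies. On $\mathcal R_3$ the norm of $\nabla_xQ$ tends to zero, and Lemma \ref{rad_lem} applies. On $\mathcal R_2$ we estimate the three terms separately. By \eqref{tight} and \eqref{tail}, the upper limit of their squared norms is at most
\[
 C\Big(R^{-1}\ln^2R+\varepsilon(U)+\int_{u\ge U}|G|^2du\,d\omega\Big).
\]
This tends to zero as $R,U\to\infty$, and \eqref{res} follows.
\end{proof}

\end{document}
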